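\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Event}{\mathcal{E}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\fl}{{\rm fl}}
\newcommand{\gcp}{{\bf g}_{\rm GECP}}
\newcommand{\gpp}{{\bf g}_{\rm GEPP}}

\title{Average-case growth\\ in the Gaussian Elimination with Complete Pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Complete pivoting is the classical safeguard against the growth of entries in the Gaussian Elimination. Its worst-case growth factor is now known to be $n^{\Theta(\log n)}$, whereas the 1990 study of Trefethen and Schreiber predicts growth of about $\sqrt n$ on random matrices. We prove that the predicted exponent is correct: for an $n\times n$ matrix with i.i.d.\ subgaussian entries, continuous or discrete, the growth factor is $n^{1/2+o(1)}$, both with high probability and in expectation. No polynomial bound seems to have been known, even for Gaussian entries. The high probability estimate remains valid in floating point arithmetic with $O(\log n)$ bits of precision. For Gaussian matrices we also find the shape of the upper tail: in a wide range of $t$, the growth factor exceeds $t\sqrt n$ with probability $\exp(-e^{\Theta(\sqrt{\log t})})$. It follows that large growth is far rarer under complete pivoting than under partial pivoting. Our main tool is a local law for the small singular values of adaptively selected submatrices.
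\end{abstract}

\tableofcontents

\section{Introduction}

The Gaussian Elimination solves a linear system $Ax=b$ by factoring a permuted copy of $A$ into two triangular matrices. The permutations come from a pivoting strategy. The {\it Gaussian Elimination with Partial Pivoting (GEPP)} pivots on the largest entry of the first remaining column. The {\it Gaussian Elimination with Complete Pivoting (GECP)}, which is the subject of this paper, pivots on the largest entry of the whole remaining matrix \cite[Chapter~9]{Higham}.

Algorithm~\ref{alg} describes GECP in exact and in floating point arithmetic at once. There, $\fl:\R\to\R$ is a fixed Borel rounding map with $|\fl(x)-x|\leq{\bf u}|x|$ for all $x$, so that underflow and overflow are excluded. The number ${\bf u}$ is the {\it unit roundoff}, and ${\bf u}=0$ gives exact arithmetic. Ties are resolved by a linear order on the positions, which may depend on the positions of the earlier pivots but not otherwise on $A$. This includes the usual rule of taking the first maximal entry in the current storage order.

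\begin{algorithm}[ht]
\caption{{\tt GECP} for an $n\times n$ matrix $A$}
\label{alg}
\begin{algorithmic}[1]
\State $S^{(0)}:=\fl(A)$, \ $I_0:=\emptyset$, \ $J_0:=\emptyset$
\For{$k=1,\dots,n$}
\State Let $(i_k,j_k)$ maximize $|S^{(k-1)}_{i,j}|$ over $i\notin I_{k-1}$, $j\notin J_{k-1}$
\State $p_k:=S^{(k-1)}_{i_k,j_k}$, \ $I_k:=I_{k-1}\cup\{i_k\}$, \ $J_k:=J_{k-1}\cup\{j_k\}$
\State For $i\notin I_k$ and $j\notin J_k$, set $S^{(k)}_{i,j}:=0$ if $p_k=0$, and otherwise
\Statex \hspace{2cm} $S^{(k)}_{i,j}:=\fl\Big(S^{(k-1)}_{i,j}-\fl\big(\fl(S^{(k-1)}_{i,j_k}/p_k)\,S^{(k-1)}_{i_k,j}\big)\Big)$
\EndFor
\end{algorithmic}
\end{algorithm}

We call $S^{(k)}$ the {\it active matrices} and $p_k$ the {\it pivots}, and we say that GECP {\it succeeds} if no pivot vanishes. Since $|p_k|$ is the largest absolute value of an entry of $S^{(k-1)}$, the {\it growth factor} is
$$
\gcp(A):=\frac{\max_{k}|p_k|}{\max_{i,j}|A_{i,j}|}
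$$
(with $\gcp(0):=1$). By Wilkinson's analysis \cite{Wilkinson}, the relative backward error of the computed solution is at most $n^{O(1)}\,{\bf u}\,\gcp(A)$.

In the same paper, Wilkinson showed that in exact arithmetic every $n\times n$ matrix satisfies
\begin{equation}\label{eq: worst}
\gcp(A)\leq \exp\Big(\frac14\log^2 n+O(\log n)\Big).
\end{equation}
The constant $1/4$ was lowered by Bisain, Edelman and Urschel \cite{BEU}. A polynomial bound was expected for a long time, but Shah and Urschel \cite{SU} recently constructed matrices with growth $n^{\Omega(\log n)}$. Thus the small growth seen in computations cannot be explained by a worst-case theorem.

An average-case explanation was proposed by Trefethen and Schreiber \cite{TS}. For several distributions of the entries, they found that the average growth under complete pivoting, measured relative to the standard deviation of the entries, is approximately $n^{1/2}$. They also observed polynomial growth under partial pivoting, and that part of their study now has a rigorous basis. For a standard Gaussian matrix, Sankar \cite{Sankar} obtained $\gpp(A)\leq n^{O(\log n)}$ with high probability, and Huang and Tikhomirov \cite{HT} proved the first polynomial bound. Urschel \cite{Urschel} reached $\sqrt n\,e^{O(\sqrt{\log n})}$, which settled a conjecture of Trefethen (see also \cite{Trefethen} for the last pivot). Spielman and Yu \cite{SY} gave a lower bound for the probability of large growth.

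For complete pivoting, we are not aware of any estimate in the literature which improves on the worst-case bound $n^{O(\log n)}$, even for Gaussian matrices. The difficulty is that already the first step of GECP inspects every entry of $A$. Our main result gives the sharp exponent for all subgaussian distributions. We say that a random variable $\xi$ is {\it $K$--subgaussian} if $\Exp\exp(\xi^2/K^2)\leq 2$.

\begin{theoremA}\label{thm: main}
For every $K\geq1$ there is $C=C(K)\geq 1$ such that the following holds. Let $n\geq2$ and $C\log n\leq\ell\leq\sqrt n/2$.
\begin{itemize}
\item Let $A$ be an $n\times n$ matrix with i.i.d.\ $K$--subgaussian entries of variance one, not necessarily centered.
\item Let GECP be performed on $A$ with a unit roundoff $0\leq{\bf u}\leq e^{-6\ell}$.
\end{itemize}
Then, with probability at least $1-e^{-\ell}$, GECP succeeds and
\begin{equation}\label{eq: main}
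C^{-1}\sqrt{n/\ell}\ \leq\ \gcp(A)\ \leq\ \sqrt n\,\exp\big(\log^2\ell+C\log\ell\big).
\end{equation}
On the same event, $|p_k|\leq\sqrt k\,\exp(\log^2\ell+C\log\ell)$ for all $k\leq n$, and
\begin{equation}\label{eq: pivotlaw}
\bigg|\frac1w\sum_{t=k+1}^{k+w}\log\frac{|p_t|}{\sqrt t}\bigg|\leq C\Big(\frac{\ell^2}{w}\Big)^{1/3}
\quad\mbox{for all integers }\ \ell^2\leq w\leq k\leq n-w.
\end{equation}
\end{theoremA}

Taking $\ell$ proportional to $\log n$, we get for every fixed $D$ that
$$
c\sqrt{n/\log n}\ \leq\ \gcp(A)\ \leq\ \sqrt n\,(\log n)^{\log\log n+O(1)}
$$
with probability at least $1-n^{-D}$ for large $n$, where the constants depend on $K$ and $D$. Taking $\ell=\log^2n$ and using \eqref{eq: worst} on the exceptional event, we get in exact arithmetic
$$
\Exp\,\gcp(A)=n^{1/2+o(1)}.
$$
Up to scaling, the theorem covers Gaussian, uniform, $\pm1$ and $0/1$ entries. Estimate \eqref{eq: pivotlaw} also identifies a leading constant: the geometric mean of $w$ consecutive pivots following step $k$ is $(1+o(1))\sqrt k$ whenever $\log^2n\ll w\ll k$. Since the condition number of $A$ is polynomial with high probability, the theorem shows that GECP typically loses only $O(\log n)$ bits of precision, whereas \eqref{eq: worst} allows for a loss of order $\log^2n$.

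Our second result shows that the relation between growth and probability in Theorem~\ref{thm: main} has the correct form.

\begin{theoremA}\label{thm: tail}
There are universal constants $c,n_0>0$ such that the following holds. Let $n\geq n_0$, let $A$ be an $n\times n$ standard Gaussian matrix, and let GECP be performed in exact arithmetic. If $2(\log\log n)^2\leq\log t\leq\frac1{12}\log^2n$, then
$$
\exp\big(-e^{11\sqrt{\log t}}\,\big)\ \leq\ \Prob\big\{\gcp(A)\geq t\sqrt n\big\}\ \leq\ \exp\big(-c\,e^{\sqrt{\log t}}\,\big).
$$
\end{theoremA}

By \eqref{eq: worst}, the upper limit on $\log t$ is optimal up to a constant factor. Theorem~\ref{thm: tail} allows us to compare the two pivoting strategies on Gaussian matrices. Their typical growth has the same exponent, but their tails are very different. For fixed $\varepsilon>0$ and large $n$, the result of \cite{SY} and Theorem~\ref{thm: tail} give, respectively,
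$$
\Prob\big\{\gpp(A)\geq n^{1/2+\varepsilon}\big\}\geq e^{-710\,\varepsilon^2\log^3n},\qquad
\Prob\big\{\gcp(A)\geq n^{1/2+\varepsilon}\big\}\leq\exp\big(-c\,e^{\sqrt{\varepsilon\log n}}\big).
$$
The second probability is eventually smaller than $\exp(-\log^Dn)$ for every $D$. In this sense, {\it complete pivoting is more reliable than partial pivoting on random input.} On the other hand, its tail is still heavier than any stretched exponential.

\bigskip

{\it Notation.} We write $[n]:=\{1,\dots,n\}$, and all logarithms are natural unless a base is shown. For a matrix $M$,

\medskip

\begin{tabular}{lp{0.7\textwidth}}
$M_{I,J}$ & is the submatrix with rows in $I$ and columns in $J$\\
$s_j(M)$, $s_{\min}(M)$ & are the $j$--th largest and the smallest singular values\\
$\|M\|$, $\|M\|_{HS}$ & are the spectral and the Hilbert--Schmidt norms\\
$\|M\|_{\max}$ & is the largest absolute value of an entry
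\end{tabular}

\medskip

\noindent In the proofs, all constants, including those in $O(\cdot)$, depend only on $K$.

\section{Outline of the proof}

\subsection{The arguments for partial pivoting}

In exact arithmetic, $S^{(k)}$ is the Schur complement of the {\it pivot block} $A_{I_k,J_k}$, so large growth requires a nearly singular pivot block. Huang and Tikhomirov \cite{HT} control the small singular values of these blocks recursively, passing from a smaller block to a larger one. We share this point of view.

The existing analyses of GEPP rest on two properties of that algorithm. The first $k$ steps do not look at the last $n-k$ columns, which therefore remain independent Gaussian vectors. Also, the unselected rows are Gaussian vectors conditioned to lie in a symmetric polytope \cite{Sankar,HT}. Under complete pivoting there are no untouched columns, and for discrete entries the tools of Gaussian convexity are unavailable as well.

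\subsection{Structure of the proofs of the main theorems}

{\bf Leaving out a row and a column.}
If row $i$ and column $j$ are not selected during the first $k$ steps, then deleting them does not change those steps. Hence $A_{I_{k+1},J_{k+1}}$ belongs to a list of only $n^2$ matrices, each of which consists of a $k\times k$ block bordered by an {\it independent} row and column. Any property of random borderings which fails with probability much less than $n^{-3}$ therefore holds at every step of GECP. The upper bound involves no conditioning on the history of the algorithm.

\medskip

{\bf A local law for the pivot blocks.}
Suppose that the entries are centered, and let $\varphi_k(\eta)=\eta+\sum_j\eta/(s_j^2+\eta^2)$, where $s_j$ are the singular values of the $k$--th block. The quantity $N=\eta\varphi_k(\eta)$ is a smoothed count of the singular values below $\eta$. In Section~\ref{s: border} we show that
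$$
\varphi_{k+1}(\eta)=\varphi_k\Big(\eta+\frac1{\varphi_k(\eta)}\Big)\,\big(1+O(\sqrt\ell\,N^{-3/2})\big).
$$
The algorithm influences the signs of these errors, so we cannot rely on cancellations. However, if we follow the shift of $\eta$ backwards in $k$, then $N$ increases by about one at each step, and the errors are absolutely summable. This determines the singular spectrum of all the blocks down to the scale of $O(\ell)$ singular values (Section~\ref{s: local}). The argument is a discrete form of the method of characteristics, which is used for local laws in \cite{SW}, for example; here the size of the block plays the role of time. For a local law at the hard edge without any selection, see \cite{CMS}.

\medskip

{\bf From the local law to the pivots.}
A product of consecutive pivots is a ratio of determinants of two blocks. The local law controls the regularized version of this ratio. The $O(\ell)$ singular values which it does not see are at least $e^{-O(\ell)}$, so they contribute a factor $e^{O(\ell^2)}$. Hence any $\lceil\ell^2\rceil$ consecutive pivots, away from the very beginning, have geometric mean $O(\sqrt n)$ (Section~\ref{s: products}). Within such a short window we use Wilkinson's deterministic argument, which costs the factor \eqref{eq: worst} with $\ell^2$ in place of $n$ (Section~\ref{s: growth}).

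\medskip

{\bf The lower bound for the tail.}
As in \cite{SY}, we produce large growth during the last steps. Using a version of the polytopes of \cite{Sankar,HT}, we show that the rows of the last $w\times w$ active matrix are conditionally i.i.d., symmetric and log-concave. By convexity, this matrix comes close to a multiple of any prescribed matrix with a probability which is not too small. We prescribe a Shah--Urschel matrix (Section~\ref{s: lower}).

\section{Singular spectrum of randomly bordered matrices}\label{s: border}

We will use the Hanson--Wright inequality in the following form.

\begin{theorem}[\cite{RV}]\label{th: HW}
Let $z$ be a random vector with independent centered $K$--subgaussian coordinates, and let $Q$ be a fixed square matrix. Then for every $\lambda>0$,
$$
\Prob\big\{|z^\top Qz-\Exp\,z^\top Qz|>C'\big(\sqrt\lambda\,\|Q\|_{HS}+\lambda\|Q\|\big)\big\}\leq2e^{-\lambda},
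$$
where $C'$ depends only on $K$.
\end{theorem}

For a $k\times k$ matrix $F$ with singular values $s_1,\dots,s_k$ and for $\eta>0$, define
$$
H_F(\eta):=\frac12\sum_{j=1}^k\log(s_j^2+\eta^2),\qquad
\varphi_F(\eta):=\eta+\sum_{j=1}^k\frac{\eta}{s_j^2+\eta^2},\qquad
N_F(\eta):=\eta\,\varphi_F(\eta).
$$
We allow $k=0$, in which case the sums are empty. Derivatives are taken in $\eta$; thus $\varphi_F=\eta+H_F'$.

\begin{lemma}\label{l: basic}
Let $F,\tilde F$ be $k\times k$ matrices, and let $\eta>0$.
\begin{itemize}
\item[(a)] The function $N_F$ is continuous and increasing, $N_F(\eta)\geq\eta^2$, and $\varphi_F(\eta)/\eta$ is non-increasing. Moreover, $|\varphi_F'|\leq\varphi_F/\eta$ and $|\varphi_F''|\leq6\varphi_F/\eta^2$.
\item[(b)] Both $|H_F-H_{\tilde F}|$ and $|N_F-N_{\tilde F}|$ are at most $k\|F-\tilde F\|/\eta$. If $F-\tilde F$ has rank at most one, then
$$
|N_F-N_{\tilde F}|\leq1,\qquad |H_F-H_{\tilde F}|\leq\log\big(1+\max(\|F\|,\|\tilde F\|)/\eta\big).
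$$
\item[(c)] If $F$ is invertible, then
$$
0\leq H_F(\eta)-\log|\det F|\leq N_F(\eta)\,\big(1+\log(1+\eta/s_{\min}(F))\big).
$$
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is checked term by term, using that the first two derivatives of $\frac{\eta}{s^2+\eta^2}$ are $\frac{s^2-\eta^2}{(s^2+\eta^2)^2}$ and $\frac{2\eta(\eta^2-3s^2)}{(s^2+\eta^2)^3}$.

For (b), let $h(s)$ be either $\frac12\log(s^2+\eta^2)$ or $\frac{\eta^2}{s^2+\eta^2}$. It is monotone and $1/\eta$--Lipschitz on $[0,\infty)$, so the first claim follows from Weyl's inequality. In the rank one case, $s_{j+1}(F)\leq s_j(\tilde F)$ and $s_{j+1}(\tilde F)\leq s_j(F)$. Hence the sums of $h$ over the two spectra differ by at most $|h(\max(\|F\|,\|\tilde F\|))-h(0)|$.

In (c), the difference equals $\frac12\sum_j\log(1+z_j)$ with $z_j=\eta^2/s_j^2$. It remains to apply the inequality $\log(1+z)\leq\frac z{1+z}(1+\log(1+z))$, which is equivalent to $\log(1+z)\leq z$.
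\end{proof}

We now add a row and a column to $F$:
\begin{equation}\label{eq: border}
F^+:=\begin{bmatrix}F&y\\ x^\top&a\end{bmatrix},\qquad x,y\in\R^k,\quad a\in\R.
\end{equation}
Adding a zero row and a zero column increases $N_F$ by one, and $F^+$ is then obtained by two changes of rank at most one. Therefore
\begin{equation}\label{eq: Nstep}
|N_{F^+}(\eta)-N_F(\eta)|\leq3.
\end{equation}
The main result of this section is a much finer comparison for a random border.

\begin{prop}\label{p: onestep}
There is $C_0=C_0(K)\geq1$ such that the following holds. Let $n\geq3$, $0\leq k<n$ and $\log n\leq\ell\leq n$. Let $F$ be a fixed $k\times k$ matrix, and let $a$ and the coordinates of $x,y$ in \eqref{eq: border} be independent centered $K$--subgaussian variables of variance one. Then with probability at least $1-n^{-3}e^{-2\ell}$, for every $\eta\in[n^{-1/2},2\sqrt n]$ such that $N:=N_F(\eta)\geq C_0\ell$,
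\begin{align}
\big|H_{F^+}(\eta)-H_F(\eta)-\log\varphi_F(\eta)\big|&\leq C_0\sqrt\ell\,N^{-1/2},\label{eq: stepH}\\
\big|\log\varphi_{F^+}(\eta)-\log\varphi_F\big(\eta+1/\varphi_F(\eta)\big)\big|&\leq C_0\sqrt\ell\,N^{-3/2}.\label{eq: stepphi}
\end{align}
\end{prop}

The proof is based on an exact formula. Let $F=\sum_js_ju_jv_j^\top$ be a singular value decomposition, put $\tilde x_j:=\langle x,v_j\rangle$ and $\tilde y_j:=\langle y,u_j\rangle$, and define
$$
\alpha:=\eta+\sum_j\frac{\eta\,\tilde x_j^2}{s_j^2+\eta^2},\qquad
\beta:=\eta+\sum_j\frac{\eta\,\tilde y_j^2}{s_j^2+\eta^2},\qquad
\gamma:=a-\sum_j\frac{s_j\,\tilde x_j\tilde y_j}{s_j^2+\eta^2}.
$$

\begin{lemma}\label{l: identity}
We have $H_{F^+}(\eta)-H_F(\eta)=\frac12\log(\alpha\beta+\gamma^2)$.
\end{lemma}
\begin{proof}
After orthogonal changes of bases, we may assume that $F={\rm diag}(s_j)$, $x=\tilde x$ and $y=\tilde y$. For a square matrix $M$, the matrix
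$\mathcal L(M):=\left[\begin{smallmatrix}\eta\Id&M\\-M^\top&\eta\Id\end{smallmatrix}\right]$
has determinant $\exp(2H_M(\eta))$. With $R:=(F^2+\eta^2\Id)^{-1}$, the Schur complement of the principal submatrix $\mathcal L(F)$ in $\mathcal L(F^+)$ is
$$
\begin{bmatrix}\eta&a\\-a&\eta\end{bmatrix}
-\begin{bmatrix}0&x^\top\\-y^\top&0\end{bmatrix}
\begin{bmatrix}\eta R&-FR\\FR&\eta R\end{bmatrix}
\begin{bmatrix}0&y\\-x&0\end{bmatrix}
=\begin{bmatrix}\alpha&\gamma\\-\gamma&\beta\end{bmatrix}.
$$
Taking determinants proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p: onestep}]
We write $\varphi=\varphi_F(\eta)$ and $N=N_F(\eta)$.

\medskip

{\bf Concentration, uniformly in $\eta$.}
Each of the six quantities
\begin{equation}\label{eq: six}
\eta(\alpha-\varphi),\quad\eta(\beta-\varphi),\quad\eta(\gamma-a),\quad
\eta^2(\alpha'-\varphi'),\quad\eta^2(\beta'-\varphi'),\quad\eta^2\gamma'
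\end{equation}
has the form $\sum_jf(s_j/\eta)\,\zeta_j$. Here $(\zeta_j)$ is one of the sequences $(\tilde x_j^2-1)$, $(\tilde y_j^2-1)$, $(\tilde x_j\tilde y_j)$, and $f(z)$ is one of the functions
$$
\frac1{1+z^2},\qquad-\frac z{1+z^2},\qquad\frac{z^2-1}{(1+z^2)^2},\qquad\frac{2z}{(1+z^2)^2}.
$$
All four satisfy $f(z)^2\leq4/(1+z^2)$. Hence each quantity in \eqref{eq: six} is a centered quadratic form in $(x,y)$ whose matrix has spectral norm at most $2$ and Hilbert--Schmidt norm at most $2\sqrt N$.

Apply Theorem~\ref{th: HW} with $\lambda=12\ell$ to these forms at all points of an $n^{-3/2}$--net of $[n^{-1/2},2\sqrt n]$ of cardinality at most $3n^2$. Apply it also to $a^2$ and to $\|x\|_2^2+\|y\|_2^2$. The total probability of failure is at most $40n^2e^{-12\ell}\leq n^{-3}e^{-2\ell}$. Outside of this event, $|a|=O(\sqrt\ell)$, $\sum_j|\zeta_j|=O(n)$, and the quantities \eqref{eq: six} are $O(\sqrt{\ell N}+\ell)$ on the net.

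Since $z\frac{d}{dz}f(z)$ is bounded, $f(s_j/\eta)$ is $O(\sqrt n)$--Lipschitz in $\eta$ on our interval. So the quantities \eqref{eq: six}, as well as $N$, are $O(n^{3/2})$--Lipschitz, and the bound $O(\sqrt{\ell N}+\ell)$ extends to the whole interval. Finally, $\eta|a|=O(\sqrt{\ell N})$, because $N\geq\eta^2$.

\medskip

{\bf Expansion.}
Put $\varepsilon:=\sqrt{\ell/N}$, and assume that $\varepsilon$ is less than a small constant. Since $\sqrt{\ell N}=\varepsilon\eta\varphi$, the above estimates say that
$$
\alpha-\varphi,\ \ \beta-\varphi,\ \ \gamma\ =\ O(\varepsilon\varphi),\qquad\quad
\alpha'-\varphi',\ \ \beta'-\varphi',\ \ \gamma'\ =\ O(\varepsilon\varphi/\eta).
$$
Using $|\varphi'|\leq\varphi/\eta$, we obtain
$$
\alpha\beta+\gamma^2=\varphi^2(1+O(\varepsilon)),\qquad
\tfrac12(\alpha\beta+\gamma^2)'=\varphi\varphi'+O(\varepsilon\varphi^2/\eta).
$$
The first relation and Lemma~\ref{l: identity} give \eqref{eq: stepH}. Differentiating the identity in that lemma, and noting that $1/\eta=\varphi/N$, we get
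$$
\varphi_{F^+}(\eta)=\varphi+\frac{\varphi'}{\varphi}+O\Big(\frac{\varepsilon\varphi}{N}\Big).
$$
By Lemma~\ref{l: basic}(a), $|\varphi_F''|\leq6\varphi/\eta^2$ everywhere on $[\eta,\infty)$. Taylor's formula therefore yields
$$
\varphi_F\Big(\eta+\frac1\varphi\Big)=\varphi+\frac{\varphi'}{\varphi}+O\Big(\frac{\varphi}{N^2}\Big).
$$
Since $|\varphi'/\varphi|\leq\varphi/N$ and $1/N\leq\varepsilon$, the ratio of the last two expressions is $1+O(\varepsilon/N)$. This is \eqref{eq: stepphi}.
\end{proof}

\section{Hereditary rules, and a local law for the pivot blocks}\label{s: local}

A {\it selection rule} is a Borel map which assigns to every $n\times n$ matrix $M$ two permutations $(i_1,\dots,i_n)$ and $(j_1,\dots,j_n)$ of $[n]$. As before, $I_k:=\{i_1,\dots,i_k\}$ and $J_k:=\{j_1,\dots,j_k\}$.

\begin{defi}\label{d: hereditary}
A selection rule is {\rm hereditary} if for all $i,j\in[n]$ and $0\leq k<n$ there are $k$--element sets $I_k^{ij}\subset[n]\setminus\{i\}$ and $J_k^{ij}\subset[n]\setminus\{j\}$, which are Borel functions of the entries of $M$ outside of row $i$ and column $j$, such that
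$$
(I_k,J_k)=(I_k^{ij},J_k^{ij})\qquad\mbox{whenever }\ i\notin I_k\ \mbox{ and }\ j\notin J_k.
$$
\end{defi}

A related property of partial pivoting appears in \cite[Lemma~4.1]{HT}.

\begin{lemma}\label{l: hereditary}
Algorithm~\ref{alg} defines a hereditary rule, for every rounding map.
\end{lemma}
\begin{proof}
Run the algorithm with row $i$ and column $j$ deleted, keeping the labels of the other rows and columns and the rule for resolving ties. Let $I_k^{ij},J_k^{ij}$ be the sets which this run produces.

Suppose that $i\notin I_k$ and $j\notin J_k$. We check by induction on $t\leq k$ that the two runs have the same first $t$ pivot positions, and that the $t$--th active matrix of the reduced run is $S^{(t)}$ without row $i$ and column $j$. This is clear for $t=0$. The position $(i_t,j_t)$ wins in the full run and is a candidate in the reduced run, so it wins there too. The update of an entry uses only that entry, the pivot, and the two entries which complete them to a rectangle. Hence the updated entries agree as well.
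\end{proof}

Let $X$ be an $n\times n$ matrix with independent centered $K$--subgaussian entries of variance one, and apply a hereditary rule to it. We put $X_k:=X_{I_k,J_k}$, and abbreviate $H_{X_k},\varphi_{X_k},N_{X_k}$ to $H_k,\varphi_k,N_k$. The value of $\varphi_k$ predicted by the quarter-circle law is
$$
\psi_k(\eta):=\frac{\eta+\sqrt{\eta^2+4k}}2,\qquad\mbox{the positive solution of }\ \psi=\eta+\frac k\psi.
$$
Note that $\sqrt k\leq\psi_k(\eta)\leq\sqrt k+\eta$.

\begin{prop}[Local law for hereditary rules]\label{p: local}
There is $C_1=C_1(K)\geq1$ such that the following holds for every hereditary rule. If $n\geq3$ and $\log n\leq\ell\leq n$, then there is an event $\Event_{\rm loc}$ of probability at least $1-e^{-2\ell}$ on which, for all $k\in[n]$ and $C_1\ell/\sqrt k\leq\eta\leq\sqrt n$,
\begin{align}
\big|\log\varphi_k(\eta)-\log\psi_k(\eta)\big|&\leq C_1\Big(\frac{\ell}{\eta\sqrt k}\Big)^{1/2},\label{eq: localphi}\\
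\big|H_{k+1}(\eta)-H_k(\eta)-\log\psi_k(\eta)\big|&\leq C_1\Big(\frac{\ell}{\eta\sqrt k}\Big)^{1/2}\qquad(k<n).\label{eq: localH}
\end{align}
\end{prop}
\begin{proof}
{\bf Definition of the event.}
Fix $i,j\in[n]$ and $0\leq k<n$, and condition on the entries of $X$ outside of row $i$ and column $j$. This fixes $I:=I_k^{ij}$, $J:=J_k^{ij}$ and $F:=X_{I,J}$. The entries of $x^\top:=X_{i,J}$, $y:=X_{I,j}$ and $a:=X_{i,j}$ keep their original joint distribution, so Proposition~\ref{p: onestep} applies. Let $\Event_{\rm loc}$ be the event that its conclusion holds for all $n^3$ triples $(i,j,k)$. Then $\Prob(\Event_{\rm loc})\geq1-e^{-2\ell}$.

Fix a realization in $\Event_{\rm loc}$. For the triple $(i_{k+1},j_{k+1},k)$, the matrices $F$ and $F^+$ are $X_k$ and $X_{k+1}$, up to the order of rows and columns. Hence the conclusion of Proposition~\ref{p: onestep} holds for every pair $(X_k,X_{k+1})$. The rest of the proof is deterministic.

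\medskip

{\bf Following a characteristic.}
Let $C_2$ be a constant which is large compared with $C_0$; the implied constants below do not depend on it. Take $k\in[n]$ and $\eta\in[n^{-1/2},\sqrt n]$ with $N_k(\eta)\geq C_2\ell$, and put $\varepsilon:=\sqrt{\ell/N_k(\eta)}$. We claim that
\begin{equation}\label{eq: claim}
\varphi_k(\eta)=\psi_k(\eta)\,(1+O(\varepsilon)).
\end{equation}
Define $\eta_k:=\eta$ and
$$
\eta_{t-1}:=\eta_t+\frac1{\varphi_{t-1}(\eta_t)},\qquad t=k,\dots,1.
$$
Set $v_t:=\varphi_t(\eta_t)$, $r_t:=N_t(\eta_t)=\eta_tv_t$ and $\tilde r_t:=N_{t-1}(\eta_t)$. Then $\eta_{t-1}=\eta_t(1+1/\tilde r_t)$, and $|r_t-\tilde r_t|\leq3$ by \eqref{eq: Nstep}. We show by downward induction on $t$ that
\begin{equation}\label{eq: char}
r_t\geq r_k+\frac{k-t}2,\qquad\eta_t^2\leq\eta^2+3(k-t).
\end{equation}
This is trivial for $t=k$. If it holds for some $t\geq1$, then $\eta_t\in[n^{-1/2},2\sqrt n]$ and $\tilde r_t\geq r_t/2\geq C_0\ell$. Thus \eqref{eq: stepphi}, applied to the pair $(X_{t-1},X_t)$ at the point $\eta_t$, gives
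\begin{equation}\label{eq: vstep}
\log v_{t-1}=\log v_t+O\big(\sqrt\ell\,r_t^{-3/2}\big).
\end{equation}
Consequently,
$$
r_{t-1}=r_t\Big(1+\frac1{\tilde r_t}\Big)\frac{v_{t-1}}{v_t}=r_t+1+O\big(\sqrt{\ell/r_t}\big)\geq r_t+\frac12.
$$
Also $\eta_{t-1}^2\leq\eta_t^2+3\eta_t^2/\tilde r_t\leq\eta_t^2+3$, since $\tilde r_t\geq\max(1,\eta_t^2)$. This completes the induction.

By \eqref{eq: char}, $\sum_t\sqrt\ell\,r_t^{-3/2}=O(\varepsilon)$. Summing \eqref{eq: vstep}, we get $v_t=v_k(1+O(\varepsilon))$ for all $0\leq t\leq k$. The block $X_0$ is empty, so
$$
v_0=\eta_0=\eta+\sum_{t=1}^k\frac{r_t}{\tilde r_t}\cdot\frac1{v_t}.
$$
It follows that
$$
\frac{v_k}{\eta+k/v_k}=1+O(\varepsilon).
$$
The function $v\mapsto\eta+k/v$ is decreasing and has the fixed point $\psi_k(\eta)$. Hence $v_k/\psi_k(\eta)$ lies between $1$ and the last ratio, and \eqref{eq: claim} follows. As $C_2$ is large, we have in particular
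\begin{equation}\label{eq: Nlower}
N_k(\eta)\geq\eta\,\psi_k(\eta)/2\geq\eta\sqrt k/2.
\end{equation}

\medskip

{\bf Removing the assumption on $N_k$.}
Now let $3C_2\ell/\sqrt k\leq\eta\leq\sqrt n$, and suppose that $N_k(\eta)<C_2\ell$. We have $N_k(\sqrt n)\geq n\geq\eta\sqrt k>C_2\ell$, so $N_k(\eta^*)=C_2\ell$ for some $\eta^*\in(\eta,\sqrt n)$. Then \eqref{eq: Nlower} at the point $\eta^*$ gives $C_2\ell\geq\eta^*\sqrt k/2\geq\frac32C_2\ell$, which is impossible. Thus $N_k(\eta)\geq C_2\ell$. For a large enough $C_1\geq3C_2$, relations \eqref{eq: claim} and \eqref{eq: Nlower} give \eqref{eq: localphi}. Together with \eqref{eq: stepH}, they give \eqref{eq: localH}.
\end{proof}

\section{Products of consecutive pivots}\label{s: products}

Let $A$ be as in Theorem~\ref{thm: main}, and put $X:=A-\Exp A$. The entries of $X$ are $O(K)$--subgaussian, and $\Exp A$ has rank at most one and norm at most $Kn$. A hereditary rule applied to $A$ is also hereditary as a function of $X$. We keep the notation $C_1$, $\Event_{\rm loc}$, $H_k$, $N_k$ of the previous section for this matrix $X$.

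The next proposition removes the regularization from \eqref{eq: localH}. It is stated for all small perturbations of $A$ at once, in order to accommodate the rounding errors.

\begin{prop}\label{p: det}
Let $n\geq3$ and $\max(C_1,\log n)\leq\ell\leq n$. Fix a hereditary rule and a realization in $\Event_{\rm loc}$ with $\|A\|_{\max}\leq n$. Let $B$ be any matrix with $\|B-A\|\leq n^{-2}$, and write $B_t:=B_{I_t,J_t}$, where $I_t,J_t$ are the sets selected for $A$. Let $\ell^2\leq w\leq k\leq n-w$ be integers such that $B_k$ and $B_{k+w}$ are invertible, and put
$$
\Lambda:=\log\frac{|\det B_{k+w}|}{|\det B_k|}-\sum_{t=k+1}^{k+w}\log\sqrt t.
$$
Then, for a constant $C'=C'(K)$,
\begin{itemize}
\item[(a)] if $s_{\min}(B_k)\geq e^{-6\ell}$, then $\Lambda\leq C'(w\ell)^{2/3}$;
\item[(b)] if $s_{\min}(B_{k+w})\geq e^{-6\ell}$, then $\Lambda\geq-C'(w\ell)^{2/3}$.
\end{itemize}
\end{prop}
\begin{proof}
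Set $r:=C_1w^{2/3}\ell^{-1/3}$ and $\eta:=r/\sqrt k$. Since $w\geq\ell^2$ and $\ell\geq C_1$, we have $C_1\ell\leq r\leq w\leq k$. In particular, $n^{-1/2}\leq\eta\leq\sqrt k$.

For $k\leq t\leq k+w$ we have $r\leq\eta\sqrt t\leq\sqrt2\,r$, so Proposition~\ref{p: local} applies to $X_t$ at the point $\eta$. Moreover, $\log\psi_t(\eta)=\log\sqrt{t+1}+O(r/k)$. Thus \eqref{eq: localphi} gives $N_t(\eta)=O(r)$, and summing \eqref{eq: localH} gives
\begin{equation}\label{eq: Hsum}
H_{k+w}(\eta)-H_k(\eta)=\sum_{t=k+1}^{k+w}\log\sqrt t+O\big(w\sqrt{\ell/r}+r\big).
\end{equation}
The matrix $B_t$ is obtained from $X_t$ by a change of rank at most one, followed by a change of norm at most $n^{-2}$. All the matrices involved have norm $O(n^2)$. By Lemma~\ref{l: basic}(b),
$$
H_{B_t}(\eta)=H_t(\eta)+O(\log n),\qquad N_{B_t}(\eta)\leq N_t(\eta)+2=O(r).
$$
For $t\in\{k,k+w\}$, put $\Phi_t:=H_{B_t}(\eta)-\log|\det B_t|$. As $\log n\leq r$, relation \eqref{eq: Hsum} becomes
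$$
\Lambda=\Phi_k-\Phi_{k+w}+O\big(w\sqrt{\ell/r}+r\big).
$$
By Lemma~\ref{l: basic}(c), we always have $\Phi_t\geq0$, and $\Phi_t=O(r\ell)$ if $s_{\min}(B_t)\geq e^{-6\ell}$. Both $w\sqrt{\ell/r}$ and $r\ell$ are $O((w\ell)^{2/3})$, which proves the two assertions.
\end{proof}

\section{The growth factor in exact and floating point arithmetic}\label{s: growth}

\subsection{Auxiliary estimates}

The first lemma is Wilkinson's argument for \eqref{eq: worst}, with a factor $2$ to spare.

\begin{lemma}[after \cite{Wilkinson}]\label{l: wilk}
Let $q_1,\dots,q_w>0$ satisfy $q_{w-j+1}\cdots q_w\leq(2\sqrt j\,q_{w-j+1})^j$ for every $j\in[w]$. Then
$$
q_w\leq(q_1\cdots q_w)^{1/w}\exp\Big(\frac14\log^2w+O(\log w)\Big).
$$
\end{lemma}
\begin{proof}
Let $m_j$ be the average of $\log q_{w-j+1},\dots,\log q_w$. For $j\geq2$,
$$
(j-1)(m_{j-1}-m_j)=m_j-\log q_{w-j+1}\leq\log(2\sqrt j).
$$
Hence $m_1-m_w\leq\sum_{j=2}^w\frac{\log(2\sqrt j)}{j-1}=\frac14\log^2w+O(\log w)$.
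\end{proof}

Next, we recall a consequence of the block inversion formula. Suppose that $B$ and its square submatrix $B_{I,J}$ are invertible, and let $Z$ be the Schur complement of $B_{I,J}$ in $B$. Then
\begin{equation}\label{eq: schur}
Z^{-1}=(B^{-1})_{J^c,I^c},\qquad (B_{I,J})^{-1}=(B^{-1})_{J,I}-(B^{-1})_{J,I^c}\,Z\,(B^{-1})_{J^c,I}.
\end{equation}

Finally, we need a lower bound on the smallest singular value of the whole matrix $A$. We use a result of Livshyts, Tikhomirov and Vershynin, which does not require centered entries.

\begin{theorem}[\cite{LTV}]\label{th: LTV}
Let $M$ be an $n\times n$ matrix with independent entries. Assume that $\Exp\|M\|_{HS}^2\leq K'n^2$ and $\sup_{z\in\R}\Prob\{|M_{i,j}-z|\leq1\}\leq\rho<1$ for all $i,j$. Then
$$
\Prob\{s_{\min}(M)\leq\varepsilon/\sqrt n\}\leq C'\varepsilon+2e^{-c'n},\qquad\varepsilon\geq0,
$$
where $C',c'>0$ depend only on $K'$ and $\rho$.
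\end{theorem}

The entries of $A$ have variance one and a bounded fourth moment. By the Paley--Zygmund inequality, there is $c=c(K)>0$ such that
\begin{equation}\label{eq: PZ}
\Prob\{|A_{i,j}-z|\geq1/2\}\geq c\qquad\mbox{for all }z\in\R.
\end{equation}
So Theorem~\ref{th: LTV} applies to $M=4A$.

\subsection{Proof of Theorem~\ref{thm: main}}

Put $W:=\exp(\log^2\ell+C_3\log\ell)$. The constant $C_3=C_3(K)$ will be fixed below, independently of the constant $C$ in the theorem. Since $C\log n\leq\ell\leq\sqrt n/2$, a large choice of $C$ makes both $n$ and $\ell/\log n$ as large as we need. In particular, we may assume that
$$
3\sqrt n\,W\leq e^\ell,\qquad5n\leq e^\ell,\qquad2K\sqrt\ell\leq n,\qquad\ell\geq C_1.
$$

{\bf The good event.}
By Lemma~\ref{l: hereditary}, the results of the last two sections apply to the pivot positions which the algorithm actually computes. We do not need these positions to agree with the ones obtained in exact arithmetic. Let
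$$
\Event:=\Event_{\rm loc}\cap\big\{s_{\min}(A)\geq2e^{-2\ell}\big\}\cap\big\{1/2\leq\|A\|_{\max}\leq2K\sqrt\ell\big\}.
$$
By Proposition~\ref{p: local}, Theorem~\ref{th: LTV}, \eqref{eq: PZ} and the subgaussian tail bound,
$$
\Prob(\Event^c)\leq e^{-2\ell}+O(\sqrt n\,e^{-2\ell})+2e^{-c'n}+(1-c)^{n^2}+2n^2e^{-4\ell}\leq e^{-\ell}.
$$
Fix a realization in $\Event$. We prove by induction on $b\in[n]$ that
\begin{equation}\label{eq: induction}
e^{-3\ell}\leq|p_b|\leq\sqrt b\,W.
\end{equation}
Assume that \eqref{eq: induction} holds for all indices less than $b$.

\medskip

{\bf Rounding errors.}
For $t<b$, let $\Delta_t$ be the difference between $S^{(t)}$ and the result of one exact elimination step applied to $S^{(t-1)}$ at the position $(i_t,j_t)$. We extend $\Delta_t$ by zeros to the rows $I_t$ and the columns $J_t$. All entries of $S^{(t-1)}$ are at most $|p_t|$ in absolute value, so the three roundings give
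$$
\|\Delta_t\|_{\max}\leq\big(4{\bf u}+3{\bf u}^2+{\bf u}^3\big)|p_t|\leq5{\bf u}|p_t|,\qquad |p_{t+1}|\leq3|p_t|.
$$
Together with the induction hypothesis and $|p_1|\leq4K\sqrt\ell$, this shows that $|p_t|\leq e^\ell$ for all $t\leq b$. Therefore
\begin{equation}\label{eq: errors}
\|S^{(0)}-A\|_{\max}+\sum_{t<b}\|\Delta_t\|_{\max}\leq5n\,{\bf u}\,e^\ell\leq e^{-4\ell}.
\end{equation}
As in the usual backward error analysis, define
$$
B:=S^{(0)}+\sum_{t<b}\Delta_t,\qquad Z_k:=S^{(k)}+\sum_{k<t<b}(\Delta_t)_{I_k^c,J_k^c},\quad0\leq k<b.
$$
For $t\geq k$, the matrix $\Delta_t$ vanishes on row $i_k$ and column $j_k$. Hence one exact step at $(i_k,j_k)$ has pivot $p_k$ and turns $Z_{k-1}$ into $Z_k$. It follows that $Z_k$ is the Schur complement of $B_k:=B_{I_k,J_k}$ in $B$ for $k<b$, and that
\begin{equation}\label{eq: dets}
|\det B_k|=|p_1\cdots p_k|,\qquad k\leq b.
\end{equation}
By \eqref{eq: errors}, $\|B-A\|\leq e^{-3\ell}\leq n^{-2}$, and so $\|B^{-1}\|\leq e^{2\ell}$.

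\medskip

{\bf Rough bounds.}
Since $Z_{b-1}=S^{(b-1)}$, the first identity in \eqref{eq: schur} gives
$$
n|p_b|\geq\|S^{(b-1)}\|\geq s_{\min}(S^{(b-1)})\geq e^{-2\ell}.
$$
This proves the lower bound in \eqref{eq: induction}. Using \eqref{eq: errors} again, we get
\begin{equation}\label{eq: Zmax}
\|Z_k\|_{\max}\leq|p_{k+1}|+e^{-4\ell}\leq2|p_{k+1}|,\qquad0\leq k<b.
\end{equation}
The second identity in \eqref{eq: schur} now gives
\begin{equation}\label{eq: Bk}
\|B_k^{-1}\|\leq e^{2\ell}+e^{4\ell}\cdot2ne^\ell\leq e^{6\ell},\qquad1\leq k<b.
\end{equation}
Further, $p_{b-j+1}\cdots p_b$ is, up to sign, a $j\times j$ minor of $Z_{b-j}$. By Hadamard's inequality and \eqref{eq: Zmax},
\begin{equation}\label{eq: hadamard}
|p_{b-j+1}\cdots p_b|\leq\big(2\sqrt j\,|p_{b-j+1}|\big)^j,\qquad j\in[b].
\end{equation}
Thus Lemma~\ref{l: wilk} applies to every final segment of the sequence $|p_1|,\dots,|p_b|$.

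\medskip

{\bf Completing the induction.}
Let $w:=\lceil\ell^2\rceil$. If $b\geq2w$, apply Proposition~\ref{p: det}(a) with $k=b-w$, which is allowed by \eqref{eq: dets} and \eqref{eq: Bk}. It shows that the geometric mean of $|p_{b-w+1}|,\dots,|p_b|$ is $O(\sqrt b)$. If $b<2w$, then \eqref{eq: hadamard} with $j=b$ shows that the geometric mean of $|p_1|,\dots,|p_b|$ is $O(\sqrt{b\ell})$.

In both cases, some final segment of length at most $4\ell^2$ has geometric mean $O(\sqrt{b\ell})$. Lemma~\ref{l: wilk} yields
$$
|p_b|\leq\sqrt b\,\exp\big(\log^2\ell+O(\log\ell)\big).
$$
The implied constant does not depend on $C_3$, because the upper bound in the induction hypothesis was used only through $|p_t|\leq e^\ell$. We take this constant as $C_3$, and \eqref{eq: induction} follows.

\medskip

{\bf Conclusion.}
By \eqref{eq: induction}, GECP succeeds, the pivots obey the stated upper bound, and $\gcp(A)\leq2\sqrt n\,W$. Consider the matrix $B$ constructed for $b=n$. It satisfies $\|B_k^{-1}\|\leq e^{6\ell}$ for all $k\in[n]$, so both parts of Proposition~\ref{p: det} apply. In view of \eqref{eq: dets}, they give \eqref{eq: pivotlaw}. Finally, \eqref{eq: pivotlaw} with $k=w=\lfloor n/2\rfloor\geq\ell^2$ shows that some pivot is at least a constant multiple of $\sqrt n$ in absolute value. Since $\|A\|_{\max}\leq2K\sqrt\ell$, the lower bound in \eqref{eq: main} follows. \qed

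\section{Random polytopes, and a lower bound for the tail}\label{s: lower}

In this section $A$ is a standard Gaussian matrix, the arithmetic is exact, and all constants are universal.

\subsection{A stable example with large growth}

An invertible matrix is {\it completely pivoted} if, when it is eliminated without permutations, each pivot is an entry of maximal absolute value in its active matrix. Its growth is then the largest absolute value of a pivot divided by that of the first one.

\begin{theorem}[Shah--Urschel \cite{SU}]\label{th: SU}
For every $m$ there is a completely pivoted $m\times m$ matrix with growth at least $m^{(1/16-o(1))\log_2m}$, where $o(1)\to0$ as $m\to\infty$.
\end{theorem}

We need the large growth to persist in a neighborhood of an explicit size. To remove ties we use a diagonal rescaling; for related stability results, see \cite{EU}.

\begin{lemma}\label{l: gadget}
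Suppose that there is a completely pivoted $m\times m$ matrix with growth $G$. Then there are $w\in[m]$ and a $w\times w$ matrix $T$ with $\|T\|_{\max}\leq1$ such that, whenever $\|\tilde T-T\|_{\max}\leq8^{-w-2}$, the last pivot of GECP on $\tilde T$ is at least $G/3$ in absolute value.
\end{lemma}
\begin{proof}
Let $q_1,\dots,q_m$ be the absolute values of the pivots. Choose $b$ with $q_b$ maximal, and then $a\leq b$ with $q_a=\min(q_1,\dots,q_b)$. Put $w:=b-a+1$. Let $M$ be the leading $w\times w$ block of the active matrix after $a-1$ steps, divided by $q_a$. It is completely pivoted, and $\|M\|_{\max}=1$. In absolute value, all its pivots are at least $1$, and the last one is at least $G$.

Define $T_{i,j}:=\theta^{i+j-2}M_{i,j}$ with $\theta:=1-\frac1{4w}$. The entries of all active matrices are rescaled by the same factors, and $\theta^{2w}\geq1/2$. So, in absolute value, the pivots of $T$ are at least $1/2$, the last one is at least $G/2$, and each pivot exceeds every other entry of its active matrix by at least $\frac1{8w}$.

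Suppose that an active matrix of $T$ is perturbed entrywise by at most $\varepsilon<\frac1{16w}$. Along the whole segment between the two matrices, the top left entry remains the unique largest one. On this segment, the four partial derivatives of $z_{ij}-z_{i1}z_{1j}/z_{11}$ are at most $1$ in absolute value. Hence the next active matrices differ by at most $4\varepsilon$. Since $4^w8^{-w-2}<\frac1{16w}$, induction shows that GECP on $\tilde T$ makes no permutations, and that its last pivot is at least $G/2-1/16\geq G/3$ in absolute value.
\end{proof}

\subsection{Distribution of the last active matrices}

A probability measure $\nu$ on $\R^w$ is {\it log-concave} if $\nu(\theta P+(1-\theta)Q)\geq\nu(P)^\theta\nu(Q)^{1-\theta}$ for all compact $P,Q$ and $\theta\in(0,1)$. Measures with log-concave densities have this property \cite{Prekopa}, and it is preserved by linear maps. The next lemma adapts the construction of \cite[Section~4]{HT} to complete pivoting.

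\begin{lemma}\label{l: polytope}
Let $1\leq k<n$, and let $\mathcal F_k$ be the $\sigma$--field generated by the first $k$ pivot positions and by the rows $A_{I_k,[n]}$. Conditionally on $\mathcal F_k$, the rows of $S^{(k)}$ are i.i.d., and their common distribution is symmetric and log-concave.
\end{lemma}
\begin{proof}
Almost surely, all minors of $A$ are non-zero and have distinct absolute values, so there are no ties. Fix a sequence of positions $(i_t,j_t)_{t\leq k}$, and eliminate along it. The pivots $p_1,\dots,p_k$ and the linear maps
$$
\Pi_t(z):=z_{J_t^c}-z_{J_t}(A_{I_t,J_t})^{-1}A_{I_t,J_t^c},\qquad0\leq t\leq k,
$$
on row vectors $z\in\R^n$ depend only on $A_{I_k,[n]}$. For $i\notin I_t$, row $i$ of the $t$--th active matrix is $\Pi_t(A_{i,[n]})$. Hence, up to a null set, GECP selects the given positions if and only if two conditions hold. First, it selects them when run on $A_{I_k,[n]}$ alone. Second, each of the other $n-k$ rows of $A$ lies in
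$$
\mathcal K:=\big\{z\in\R^n:\ \|\Pi_{t-1}(z)\|_\infty\leq|p_t|\ \mbox{ for all }t\in[k]\big\}.
$$
This is a symmetric convex set with non-empty interior, determined by $A_{I_k,[n]}$. Given $\mathcal F_k$, the other rows are therefore independent standard Gaussian vectors conditioned on $\mathcal K$. The rows of $S^{(k)}$ are their images under $\Pi_k$.
\end{proof}

\begin{lemma}\label{l: plant}
Let $Z$ be a $w\times w$ matrix whose rows are i.i.d.\ with a symmetric log-concave distribution $\nu$. Assume that for some $R,\lambda>0$,
\begin{equation}\label{eq: typical}
\Prob\big\{Z\mbox{ is invertible},\ \ \|Z\|_{\max}\leq R,\ \ \|Z^{-1}\|_{\max}\leq(\lambda w^2)^{-1}\big\}\geq1/2.
\end{equation}
Then for every $w\times w$ matrix $T$ with $\|T\|_{\max}\leq1$ and every $\delta\in(0,1]$,
$$
\Prob\big\{\|\lambda^{-1}Z-T\|_{\max}\leq\delta\big\}\geq(4w)^{-w}\Big(\frac{\lambda\delta}{3R}\Big)^{w^2}.
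$$
\end{lemma}
\begin{proof}
Since $w\|Z\|_{\max}\|Z^{-1}\|_{\max}\geq1$, the assumption implies $\lambda\leq R$. Put $\kappa:=\frac1{4w}(\frac{\lambda\delta}{3R})^w$ and
$$
V:=\big\{z\in\R^w:\ \nu\big(z+[-\lambda\delta,\lambda\delta]^w\big)\geq\kappa\big\}.
$$
The set $V$ is symmetric and convex, because $\nu$ is symmetric and log-concave.

Cover $[-R,R]^w$ by at most $(3R/(\lambda\delta))^w$ cubes of side $\lambda\delta$. A cube which contains a point outside of $V$ has measure less than $\kappa$. Hence $\nu([-R,R]^w\setminus V)\leq\frac1{4w}$. By the union bound over the rows, there is a matrix $Z_0$ which satisfies the conditions in \eqref{eq: typical} and has all its rows in $V$.

Let $z$ be a row vector with $\|z\|_\infty\leq\lambda$. Then $z=(zZ_0^{-1})Z_0$ and $\|zZ_0^{-1}\|_1\leq1$, so $z$ belongs to the symmetric convex hull of the rows of $Z_0$. Thus $z\in V$. In particular, all rows of $\lambda T$ lie in $V$. By independence, the probability in question is at least $\kappa^w$.
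\end{proof}

To verify \eqref{eq: typical} we use a routine estimate, whose proof is given in the Appendix.

\begin{lemma}\label{l: inverse}
With probability tending to one as $n\to\infty$, we have $\|A^{-1}\|_{\max}\leq n^{-1/2}\log^2n$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm: tail}}

Write $\tau:=\sqrt{\log t}$, so that $\sqrt2\log\log n\leq\tau\leq(\log n)/\sqrt{12}$. We assume throughout that $n$, and hence $\tau$, is large.

For the upper bound, apply Theorem~\ref{thm: main} with $\ell:=e^{\tau-C}$. This value lies in $[C\log n,\sqrt n/2]$, and $\log^2\ell+C\log\ell=\tau(\tau-C)<\log t$. The upper bound follows with $c=e^{-C}$.

For the lower bound, let $m:=\lfloor e^{3.4\tau}\rfloor$, and note that $m<n$. Since $3.4^2/(16\log2)>1.04$, Theorem~\ref{th: SU} provides a completely pivoted $m\times m$ matrix with growth $G\geq t^{1.03}$. Take $w\leq m$ and $T$ from Lemma~\ref{l: gadget}, and set
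$$
Z:=S^{(n-w)},\qquad\mathcal F:=\mathcal F_{n-w},\qquad R:=e^{\log^2n},\qquad\lambda:=\frac{\sqrt n}{w^2\log^2n},\qquad\delta:=8^{-w-2}.
$$
By Lemma~\ref{l: inverse} and the Gaussian tail bound, the event
$$
\Event_{\rm typ}:=\big\{\|A\|_{\max}\leq\log n,\ \ \|A^{-1}\|_{\max}\leq n^{-1/2}\log^2n\big\}
$$
has probability at least $3/4$. On this event, $\|Z\|_{\max}\leq R$ by \eqref{eq: worst}, and $\|Z^{-1}\|_{\max}\leq(\lambda w^2)^{-1}$ by \eqref{eq: schur}.

By Markov's inequality, $\Prob(\Event_{\rm typ}\,|\,\mathcal F)\geq1/2$ with probability at least $1/2$. Condition on such a realization of $\mathcal F$. The number $\|A\|_{\max}=|p_1|$ is $\mathcal F$--measurable, so it is at most $\log n$. Lemmas~\ref{l: polytope} and~\ref{l: plant} give
$$
\Prob\big\{\|\lambda^{-1}Z-T\|_{\max}\leq\delta\ \big|\ \mathcal F\big\}
\geq\exp\big(-O(w^3+w^2\log^2n)\big)\geq2\exp(-e^{11\tau}),
$$
where we used $\lambda\geq n^{-2}$, $w\leq e^{3.4\tau}$ and $\log n\leq e^\tau$. The last $w$ steps of GECP on $A$ are the steps of GECP on $Z$. So, on the last event, Lemma~\ref{l: gadget} yields
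$$
\gcp(A)\geq\frac{\lambda G}{3\log n}\geq\frac{\sqrt n\,t^{1.03}}{3e^{9.8\tau}}\geq t\sqrt n.
$$
Averaging over $\mathcal F$ completes the proof. \qed

\section{Further questions}

{\bf The exact order of the growth factor.}
Theorem~\ref{thm: main} leaves a gap of $(\log n)^{\log\log n+O(1)}$ between the upper and the lower estimates for the typical growth. We expect the lower estimate $\sqrt{n/\log n}$ to be the correct order for Gaussian matrices. Our loss comes from the worst-case treatment of windows of $O(\log^2n)$ steps. To avoid it, one would have to understand the $O(\log n)$ smallest singular values of the pivot blocks, which Proposition~\ref{p: local} does not resolve.

\medskip

{\bf The constant in the tail.}
Theorem~\ref{thm: tail} determines the doubly logarithmic order of the tail up to a constant factor. Both bounds come from the worst-case growth in a small dimension, so finding the constant is likely to require precise information about that extremal problem.

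\medskip

{\bf Rook pivoting.}
The search for a rook pivot passes through rows and columns which are not selected, and deleting one of them can change the outcome. So the proof of Lemma~\ref{l: hereditary} does not carry over to this strategy. It would be interesting to know whether the exponent $1/2$ is correct for rook pivoting as well.

\appendix

\section{Proof of Lemma~\ref{l: inverse}}

Let $g,h$ be standard Gaussian vectors in $\R^n$, with $A,g,h$ independent. The norm of the first column of $A^{-1}$ is the reciprocal of the distance from the first row of $A$ to the span of the other rows. It is therefore distributed as $1/|g_1|$. By rotational invariance, $\|A^{-1}h\|_2$ is distributed as $\|h\|_2/|g_1|$.

Given $A$, the variable $\|A^{-1}h\|_2^2$ has mean $\|A^{-1}\|_{HS}^2$ and second moment at most $3\|A^{-1}\|_{HS}^4$. By the Paley--Zygmund inequality, it exceeds half of its mean with probability at least $1/12$. Hence
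$$
\Prob\big\{\|A^{-1}\|_{HS}^2>n\log n\big\}\leq12\,\Prob\big\{2\|h\|_2^2>g_1^2\,n\log n\big\}\longrightarrow0.
$$

Next, $A^{-1}$ has the same distribution as $UA^{-1}V$, where $U,V$ are Haar orthogonal matrices independent of each other and of $A$. Given $A$, every entry of $UA^{-1}V$ is distributed as $g^\top A^{-1}h/(\|g\|_2\|h\|_2)$. By Theorem~\ref{th: HW}, for large $n$ this ratio is $O(n^{-1}\|A^{-1}\|_{HS}\log n)$ with probability at least $1-n^{-3}$. A union bound over the entries shows that $\|A^{-1}\|_{\max}=O(n^{-1/2}\log^{3/2}n)$ with probability tending to one. \qed

\end{document}
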